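\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\nn}{\mathfrak{n}}
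\newcommand{\ind}{\mathbf{1}}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Shallow-water convergence of gravity water waves in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two-dimensional gravity water waves on the real line converge, in the shallow-water limit, to two counter-propagating solutions of the Korteweg--de Vries equation (KdV) with arbitrary $L^2$ initial profiles. The convergence holds in the energy norm and on every bounded interval of KdV time. Earlier justifications of KdV from the water wave equations require smooth profiles, and the $L^2$-level had been reached only for model equations. We also obtain an error estimate valid for all small solutions, with no long-wave assumption, and the optimal rate $\dl^{2\s/5}$ for profiles in $H^\s$, $0<\s<\frac12$. The proof does not use complete integrability. We first extend the cubic lifespan of Harrop-Griffiths, Ifrim, and Tataru by a logarithmic factor. A single normal form reduction then compares the solution with KdV in a negative Sobolev space, and conservation of energy upgrades this comparison to $L^2$.
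\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gravity water waves}

We consider the irrotational motion of an ideal fluid filling the region $\{(x,y):x\in\R,\ -1<y<\eta(t,x)\}$, with gravity normalized to $1$ and no surface tension. Let $\phi$ be the velocity potential, and set
\[
v=\dx\big[\phi(t,x,\eta(t,x))\big],\qquad I=\int_{-1}^{\eta}\dx\phi\,dy .
\]
The flux $I$ is determined by $U=(\eta,v)$. In the formulation of Zakharov \cite{Za} and Craig and Sulem \cite{CS}, the free-surface Euler equations read
\begin{equation}\label{WW}
\begin{cases}
\dt\eta+\dx I=0,\\[1mm]
\dt v+\dx\Big(\eta+\dfrac{v^2}{2}-\dfrac{(\dx I-v\,\dx\eta)^2}{2(1+(\dx\eta)^2)}\Big)=0.
\end{cases}
\end{equation}
They conserve the energy $H=\frac12\int(\eta^2+vI)\,dx$.

Linear waves have phase speed and frequency
\begin{equation}\label{disp}
\cc(\xi)=\sqrt{\frac{\tanh\xi}{\xi}},\qquad
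\om(\xi)=\xi\,\cc(\xi)=\xi-\tfrac16\xi^3+\tfrac{19}{360}\xi^5+O(\xi^7).
\end{equation}
With $D=-i\dx$, the right- and left-moving parts of a solution are
\[
z_\pm=\tfrac12\big(\eta\pm\cc(D)v\big),\qquad z=(z_+,z_-).
\]
Thus $\eta=z_++z_-$, and the quadratic part of $H$ is $\|z\|_{L^2}^2$.

Let $\dl>0$ be the ratio of the depth to the horizontal length scale. We define the scaled solution $Z=(Z_+,Z_-)$ by
\begin{equation}\label{scale}
z(t,x)=\dl^2Z(\dl^3t,\dl x),\qquad\text{so that}\qquad
\|z\|_{H^k}=\dl^{\frac32}\|\jb{\dl D}^kZ\|_{L^2}.
\end{equation}
The classical prediction \cite{KdV} is that $Z_\pm(t,x)\approx u_\pm(t,x\mp\dl^{-2}t)$ in the shallow-water limit $\dl\to0$, where
\begin{equation}\label{KDV}
\dt u_\pm\pm\big(\tfrac16\dx^3u_\pm+\tfrac34\dx(u_\pm^2)\big)=0 .
\end{equation}
Under \eqref{scale}, the physical energy controls the $L^2$-norm of the profiles $u_\pm$ and nothing more. Since KdV is globally well-posed in $L^2(\R)$ \cite{Bo}, the prediction makes sense for all profiles of finite energy. The purpose of this paper is to prove it for all such profiles.

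\subsection{Earlier results}

The KdV approximation of \eqref{WW} was justified by Craig \cite{Cr} and, for two counter-propagating waves, by Schneider and Wayne \cite{SW}; see also \cite{KN,BCL,AL} and the book \cite{La}. These works require profiles with many derivatives. They rely on quasilinear energy estimates, whose Gronwall factor involves at least $\int\|\dx Z\|_{L^\infty}dt$.

Rough profiles have so far been treated for simpler equations. Our starting point is the following theorem of Chapouto, Li, Oh, and Zhao on the intermediate long wave equation (ILW).

\begin{oldtheorem}[\cite{CLOZ}]\label{THM:A}
On $\R$ or $\mathbb T$, suppose that the initial data for the scaled ILW with depth $\dl$ converge in $L^2$ as $\dl\to0$. Then the solutions converge in $C([-T,T];L^2)$ to the corresponding KdV solution, for every $T>0$.
\end{oldtheorem}

In \cite{CLOZ}, high frequencies are controlled by the complete integrability of ILW \cite{HKV}, and low frequencies by an infinite sequence of normal form reductions; see also \cite{CHLO}. For the Fermi--Pasta--Ulam system, low-regularity KdV limits were proved in \cite{HKY,KY,HJ2}. Koch and Liu \cite{KL} treated $L^2$-data on arbitrary time intervals by using the conserved Hamiltonian, and $H^s$-data, $s>-\frac34$, locally in time. For the good Boussinesq equation, Harrop-Griffiths \cite{HG} reached $H^{-1/2}$, improving on \cite{HY,HJ1}.

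All of these equations are well-posed in $L^2$. No such theory is available for the quasilinear system \eqref{WW}, and there is no Lax pair to replace it. To our knowledge, no KdV limit with rough profiles was known for \eqref{WW}.

\subsection{Shallow-water regime: main results}

Our first result is the counterpart of Theorem~\ref{THM:A} for the water wave equations on the real line. All functions of $x$ in the statements are real-valued.

\begin{theorem}\label{THM:1}
Let $u_0=(u_{0,+},u_{0,-})\in L^2(\R)^2$, and let $u_\pm$ solve \eqref{KDV} with data $u_{0,\pm}$. Suppose that $Z_0^\dl\to u_0$ in $L^2$ as $\dl\to0$, and that
\begin{equation}\label{hyp}
\sup_{0<\dl\le1}\|\jb{\dl D}^{20}Z^\dl_0\|_{L^2}<\infty .
\end{equation}
Let $T>0$. Then, for all small $\dl$, the scaled water wave $Z^\dl$ with data $Z_0^\dl$ exists on $[-T,T]$, and
\[
\lim_{\dl\to0}\ \sup_{|t|\le T}\big\|Z^\dl_\pm(t)-u_\pm(t,\,\cdot\mp\dl^{-2}t)\big\|_{L^2}=0 .
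\]
\end{theorem}

Condition \eqref{hyp} places no restriction on $u_0$: it holds, for instance, if $Z_0^\dl$ is the truncation of $u_0$ to frequencies $|\xi|\le\dl^{-1}$. It concerns only waves shorter than the depth of the fluid, where some smoothness is needed to solve \eqref{WW} at all. We have not tried to lower the exponent $20$.

Theorem~\ref{THM:1} follows from estimates that are uniform over all bounded data. Throughout the paper, we set
\begin{equation}\label{N}
N=\dl^{-\frac25},\qquad \vt(\xi)=\min\big(1,N^{-1}\jb{\xi}\big),
\end{equation}
and $\PP_{\le L}$ denotes the projection onto frequencies $|\xi|\le L$. We write \eqref{KDV} in the fixed frame as
\begin{equation}\label{KDVd}
\dt w_\pm\pm\big(\dl^{-2}\dx w_\pm+\tfrac16\dx^3w_\pm+\tfrac34\dx(w_\pm^2)\big)=0 .
\end{equation}

\begin{theorem}\label{THM:2}
Let $K>0$ and $0<\s<\frac12$. There exist $\dl_0,c,C>0$ with the following property. Let $0<\dl\le\dl_0$ and $\|\jb{\dl D}^{20}Z_0\|_{L^2}\le K$. Then the scaled water wave $Z$ with data $Z_0$ exists for $|t|\le c\log\frac1\dl$. If $w=(w_+,w_-)$ solves \eqref{KDVd} with $w(0)=Z_0$, then, on this interval,
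\begin{align}
\|Z(t)-w(t)\|_{H^{-\s}}&\le Ce^{C|t|}\,\dl^{\frac{2\s}5},\label{main1}\\
\|Z(t)-w(t)\|_{L^2}&\le Ce^{C|t|}\big(\|\vt(D)^\s Z_0\|_{L^2}+\dl^{\frac25}\big).\label{main2}
\end{align}
\end{theorem}

By \eqref{main2}, KdV is accurate in the energy norm whenever the energy of the data lies at frequencies $o(\dl^{-2/5})$. For data bounded in $H^\s$, the error is $O(\dl^{2\s/5})$. Neither statement can be improved.

\begin{theorem}\label{THM:3}
There exist $\gamma_*,c>0$ such that the following holds for all small $\dl$. Suppose that $Z_{0,-}=0$, that $\widehat Z_{0,+}$ is supported in $\{\frac N2\le|\xi|\le N\}$, and that $N^{-1}\le\|Z_0\|_{L^2}\le\gamma_*$. Then
\[
\sup_{0\le t\le1}\|\PP_{\le N}(Z-w)(t)\|_{L^2}\ge c\|Z_0\|_{L^2}.
\]
\end{theorem}

The choice $\|Z_0\|_{L^2}=\gamma_*$ shows that the threshold $\dl^{-2/5}$ and the rate in \eqref{main1} are optimal. The choice $\|Z_0\|_{L^2}=N^{-\s}$ shows that the rate for $H^\s$-data is optimal.

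The proof of Theorem~\ref{THM:2} has two ingredients:
\begin{itemize}
\item[(i)] a long-time Sobolev bound at the scale of the depth, which controls the very high frequencies;
\item[(ii)] a normal form reduction, which turns the frequencies below $N$ into an approximate solution of KdV, with an error of size $N^{-\s}$ in $H^{-\s}$.
\end{itemize}

For (i), observe from \eqref{scale} that our data have size $\eps\sim\dl^{3/2}$ before scaling, so that the KdV time $\dl^{-3}$ is of order $\eps^{-2}$. Harrop-Griffiths, Ifrim, and Tataru \cite{HIT} proved that solutions of size $\eps$ live for a time $c\eps^{-2}$, and their theorem is an essential input here. We need to go beyond every multiple of $\eps^{-2}$.

\begin{proposition}\label{PROP:high}
There exist $\eps_0,c>0$ such that, if $\|z(0)\|_{H^{20}}\le\eps\le\eps_0$, then the solution to \eqref{WW} exists in $H^{17}$ for $|t|\le c\eps^{-2}\log\frac1\eps$ and satisfies $\|z(t)\|_{H^5}\le2\eps$ there.
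\end{proposition}

After scaling, this gives only an $L^2$-bound at frequencies $|\xi|\les\dl^{-1}$, and hence no equicontinuity. Ingredient (ii), stated as Proposition~\ref{PROP:low}, needs nothing more. We can therefore reverse the order of the argument in \cite{CLOZ}. We first prove convergence in $H^{-\s}$. Since both flows conserve energy, it then follows that no energy has escaped to high frequencies.

\begin{remark}
Theorem~\ref{THM:2} contains no long-wave assumption. It applies to \emph{every} solution with $\|z(0)\|_{H^{20}}\le\eps\ll1$, upon choosing $\dl=\eps^{2/3}$. In the original variables, \eqref{main1} says that the part of such a solution at frequencies $o(\eps^{2/5})$ follows KdV, with error $o(\eps)$ in $L^2$, up to any fixed multiple of the time $\eps^{-2}$.
\end{remark}

\begin{remark}
Normal form reductions for dispersive equations go back to Shatah \cite{Sh}; for KdV at low regularity see \cite{BIT}, and for KdV limits see \cite{CLOZ,KY}. The fact that a smooth frequency truncation, unlike a sharp one, is compatible with the KdV flow appears in \cite{CKSTT}. The exponent $\frac{2\s}5$ is familiar from \cite{HKY,KY}. Dispersive estimates were used to lengthen the lifespan of water waves in infinite depth in \cite{Zh}.

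We do not treat periodic waves. Our proof of Proposition~\ref{PROP:high} uses dispersion on the line, and we would also need the lifespan theorem uniformly in the period.
\end{remark}

\section{Preliminaries}

\subsection{Notations}

We write $A\les B$ for $A\le CB$ and $\jb{\xi}=(1+\xi^2)^{1/2}$. We denote the $L^2(\R)$-norm by $\|\cdot\|$ and the real inner product by $(\cdot,\cdot)$, and we set $C_TH^s=C([0,T];H^s)$. The Fourier transform is unitary. The bilinear operator with symbol $m$ is defined by
\[
\mathcal F\big(\Op[m](f,g)\big)(\xi)=\frac1{\sqrt{2\pi}}\int_{\xi=\xi_1+\xi_2}m(\xi_1,\xi_2)\widehat f(\xi_1)\widehat g(\xi_2)\,d\xi_1 .
\]
Since $\cc(\xi)\sim\jb\xi^{-1/2}$, we have $\|z\|_{H^k}\les\|U\|_{H^k}\les\|z\|_{H^{k+1}}$.

The system \eqref{WW} is invariant under $(t,v)\mapsto(-t,-v)$ and under $(x,v)\mapsto(-x,-v)$. Each of these symmetries exchanges $z_+$ with $z_-$, and exchanges the two equations in \eqref{KDVd}. Hence we consider only $t\ge0$, and estimates proved for $Z_+$ also hold for $Z_-$.

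\subsection{On the dispersion relation}

The function $\om$ is smooth, odd, and increasing, and $|\om^{(j)}(\xi)|\les_j\jb\xi^{1/2-j}$.

\begin{lemma}\label{LEM:om}
\textup{(i)} Let $\xi_1+\xi_2+\xi_3=0$ and $\ell=\max_j|\xi_j|$. Then
\begin{align}
|\om(\xi_1)+\om(\xi_2)+\om(\xi_3)|&\ges|\xi_1\xi_2\xi_3|\jb\ell^{-\frac52},\label{res1}\\
|\om(\xi_1)+\om(\xi_2)-\om(\xi_3)|&\ges|\xi_3|\jb\ell^{-\frac12}.\label{res2}
\end{align}
\textup{(ii)} For $L\ge1$, we have $\int_0^L\|e^{\pm it\om(D)}f\|_{L^\infty}dt\les L^{5/6}\|f\|_{H^1}$.
\end{lemma}

\begin{proof}
(i) We have $\cc'(\xi)<0$ for $\xi>0$, because $\xi<\sinh\xi\cosh\xi$. In view of the behavior of $\cc$ at $0$ and at $\infty$, this gives $-\cc'(\xi)\sim\xi\jb\xi^{-5/2}$. For \eqref{res1} we may assume that $\xi_1,\xi_2\ge0$, so that $\ell=\xi_1+\xi_2$. The left-hand side then equals
\[
\xi_1\big(\cc(\xi_1)-\cc(\ell)\big)+\xi_2\big(\cc(\xi_2)-\cc(\ell)\big)
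\ges\xi_1(\ell^2-\xi_1^2)\jb\ell^{-\frac52}\ge\xi_1\xi_2\ell\jb\ell^{-\frac52}.
\]
Since $\om$ is odd and increasing, $\om(\xi_1)+\om(\xi_2)$ has the sign of $\xi_1+\xi_2=-\xi_3$. Hence the left-hand side of \eqref{res2} is at least $|\om(\xi_3)|$.

(ii) For $\xi>0$, write $\om=\sqrt{\xi h}$ with $h=\tanh\xi$. Then
\[
\frac{\om''}{\om}=\frac{h''}{2h}-\frac14\Big(\frac1\xi-\frac{h'}h\Big)^2<0 .
\]
Moreover, $\om'''(0)=-1$, and $|\om''(\xi)|\sim|\xi|^{-3/2}$ for large $|\xi|$. Van der Corput's lemma, applied near the origin and on dyadic intervals, yields
\[
\Big|\int e^{i(x\xi\pm t\om(\xi))}\jb\xi^{-2}d\xi\Big|\les\jb t^{-\frac13}.
\]
The $TT^*$ argument and Schur's test give $\|e^{\pm it\om(D)}f\|_{L^2([0,L];L^\infty)}\les L^{1/3}\|f\|_{H^1}$. The claim follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Expansion of the equations}

Let $\TT=i\tanh D=\dx\cc(D)^2$ and $\A=\operatorname{diag}(i\om(D),-i\om(D))$. Both operators are skew-adjoint. Define
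\begin{equation}\label{Q}
\begin{split}
\QQ_\pm&=\tfrac12\big(\eta v+\TT(\eta\TT v)\big)\pm\tfrac14\cc(D)\big(v^2-(\TT v)^2\big),\\
H_3&=\tfrac12\int\eta\big(v^2-(\TT v)^2\big)dx .
\end{split}
\end{equation}
Since $\eta=z_++z_-$ and $v=\cc(D)^{-1}(z_+-z_-)$, we have $\frac{\delta}{\delta z_\pm}=\frac{\delta}{\delta\eta}\pm\cc(D)^{-1}\frac{\delta}{\delta v}$. It follows that
\begin{equation}\label{Ham}
\dx\QQ=\tfrac12\A\nabla H_3(z).
\end{equation}

\begin{lemma}\label{LEM:exp}
The system \eqref{WW} can be written as
\begin{equation}\label{sys}
\dt z+\A z+\dx(\QQ+\RR)=0 ,
\end{equation}
where the following holds. Let $j\ge1$ be an integer, and suppose that $\|U\|_{H^{j+3}}$ is small. Set $\beta_j=\|(\eta,v,\TT v)\|_{W^{j+2,\infty}}$, so that $\beta_j\les\|U\|_{H^{j+3}}$. Then
\begin{equation}\label{QR}
\|\QQ\|_{H^j}\les\beta_j\|U\|_{H^{j+3}},\qquad
\|\RR\|_{H^j}\les\beta_j\|U\|_{H^{j+3}}^2,\qquad
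\big|H-\|z\|^2\big|\les\|U\|_{H^4}^3 .
\end{equation}
\end{lemma}

\begin{proof}
Flatten the fluid domain by $y=s+(1+s)\eta(x)$, $-1<s<0$, and let $F$ be the gradient of the potential in the variables $(x,s)$. Put
\[
P=\begin{pmatrix}1+\eta&-(1+s)\dx\eta\\[1mm]-(1+s)\dx\eta&\dfrac{1+(1+s)^2(\dx\eta)^2}{1+\eta}\end{pmatrix}.
\]
Let $\Pi$ be the orthogonal projection, in $L^2$ of the strip, onto gradients of $H^1$-functions vanishing at $s=0$. The Laplace problem for $\phi$ states that $F-(v,0)$ lies in the range of $\Pi$ and that $\Pi(PF)=0$. Therefore
\[
F+\Pi(P-1)F=(1-\Pi)(v,0),\qquad I=\int_{-1}^0(PF)_1\,ds .
\]
The projection $\Pi$ commutes with horizontal translations, and so is bounded on $L^2_sH^k_x$. By the Neumann series, the map $v\mapsto I$ is bounded on $H^k$ and depends analytically on small $\eta\in W^{k+1,\infty}$. The first two Taylor coefficients are classical \cite{CS,La}, and we obtain
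\[
I=\cc(D)^2v+\eta v+\TT(\eta\TT v)+R_1,\qquad \|R_1\|_{H^k}\les\|\eta\|_{W^{k+1,\infty}}^2\|v\|_{H^k}.
\]
This implies the bound for $H$. It also shows that $r=\dx I-v\dx\eta-\TT v$ satisfies $\|r\|_{H^j}\les\beta_j\|v\|_{H^{j+1}}$.

The flux in the second equation of \eqref{WW} equals $\eta+\frac12v^2-\frac12(\TT v)^2+R_2$, where
\[
R_2=\frac{(\dx\eta)^2(\TT v)^2-2r\,\TT v-r^2}{2(1+(\dx\eta)^2)} .
\]
Thus \eqref{sys} holds with $\RR_\pm=\frac12(R_1\pm\cc(D)R_2)$. The remaining bounds follow from the Leibniz rule and the algebra property of $H^j$.
\end{proof}

\subsection{Stability for KdV}

Let $S(t)=\exp(-t(\dl^{-2}\dx+\frac16\dx^3))$, and consider the forced equation
\begin{equation}\label{fKDV}
\dt Y+\dl^{-2}\dx Y+\tfrac16\dx^3Y+\tfrac34\dx(Y^2)=F .
\end{equation}
By a solution with $F=0$ and $L^2$-data we mean the global solution of \cite{Bo}. Its $L^2$-norm is conserved. The next lemma is a standard consequence of \cite{Bo,KPV}.

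\begin{lemma}\label{LEM:KdV}
Let $0<\s<\frac12$ and $M,T>0$. Let $w$ and $\widetilde w$ solve \eqref{fKDV} with $F=0$ and with $L^2$-norms at most $M$. Let $Y\in C^1([0,T];H^3)$ solve \eqref{fKDV}, with $\|Y\|_{C_TL^2}+\|F\|_{C_TH^{-\s}}\le M$. Set
\[
d=Y-w,\qquad\rho=\|d(0)\|_{H^{-\s}}+\|F\|_{C_TH^{-\s}}.
\]
Then the following statements hold, with $C=C(M,\s)$.

\textup{(i)} $\|w-\widetilde w\|_{C_TL^2}\le Ce^{CT}\|w(0)-\widetilde w(0)\|$ and $\|w\|_{C_TH^\s}\le Ce^{CT}\|w(0)\|_{H^\s}$.

\textup{(ii)} $\|d\|_{C_TH^{-\s}}\le Ce^{CT}\rho$.

\textup{(iii)} If $T=1$ and $M$ is small, then, for $0\le t\le1$,
\[
\|w(t)-S(t)w(0)\|\les M^2,\qquad
\Big\|d(t)-S(t)d(0)-\int_0^tS(t-t')F(t')\,dt'\Big\|_{H^{-\s}}\les_\s M\rho .
\]
\end{lemma}

\begin{proof}
A translation removes the term $\dl^{-2}\dx$, so no constant depends on $\dl$. Let $X^s$ be the Bourgain space $X^{s,b}$ associated with $S(t)$, restricted to $[0,\tau]$ with $\tau\le1$. By the bilinear estimate of \cite{KPV}, there are $b\in(\frac12,1)$ and $\theta>0$ such that
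\begin{equation}\label{bil}
\Big\|\int_0^tS(t-t')\dx(fg)\,dt'\Big\|_{X^s}\les\tau^\theta\|f\|_{X^s}\|g\|_{X^s},\qquad s\in\{-\s,0\}.
\end{equation}
Since $\jb{\xi_1+\xi_2}^\s\le\jb{\xi_1}^\s+\jb{\xi_2}^\s$, the $X^\s$-norm of the same integral is $O(\tau^\theta(\|f\|_{X^\s}\|g\|_{X^0}+\|f\|_{X^0}\|g\|_{X^\s}))$. Also, $X^s\subset C_\tau H^s$, and the Duhamel integral of $F$ is $O(\|F\|_{C_\tau H^s})$ in $X^s$.

Choose $\tau=\tau(M,\s)$ so that $\tau^\theta M$ is small. The contraction argument and uniqueness in $X^s$ show that $\|w\|_{X^0}$, $\|\widetilde w\|_{X^0}$, and $\|Y\|_{X^{-\s}}$ are $O(M)$. The nonlinearity in the equation for $d$ is $\frac34\dx((Y+w)d)$. Hence \eqref{bil} gives $\|d\|_{X^{-\s}}\les\rho$. The bounds in (i) follow on $[0,\tau]$ in the same way. Since the $L^2$-norms remain at most $M$, we can iterate with a fixed step, which proves (i) and (ii). For small $M$ we may take $\tau=1$, and (iii) is then \eqref{bil} applied to $w^2$ and to $(Y+w)d$.
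\end{proof}

\section{Shallow-water convergence in $L^2$}\label{SEC:PF}

In this section, we deduce the three theorems from Proposition~\ref{PROP:high} and the following proposition, which is proved in Section~\ref{SEC:NF}. Set $\om_\dl(\xi)=\dl^{-3}\om(\dl\xi)$. Let $\chi$ be a smooth even function such that $0\le\chi\le1$, $\chi=1$ on $[-N,N]$, $\chi=0$ outside $[-2N,2N]$, and $|\chi'|\les N^{-1}$.

\begin{proposition}\label{PROP:low}
Let $K>0$ and $0<\s<\frac12$, and let $\dl$ be small depending on $K$. Let $Z\in C_TH^{17}$ be a scaled water wave. Set
\begin{equation}\label{gT}
\gamma=\|\jb{\dl D}^5Z\|_{C_TL^2},\qquad\Theta=N^{-1}+\|\vt(D)Z\|_{C_TL^2},
\end{equation}
and assume that $\gamma\le2K$. Then there is a real-valued $Y\in C^1([0,T];L^2)$, with frequency support in $[-4N,4N]$, such that
\begin{equation}\label{low1}
\|Y-\chi(D)Z_+\|_{C_TL^2}\les N^{-\frac32}\gamma\Theta
\end{equation}
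and
\begin{equation}\label{low2}
\dt Y+i\om_\dl(D)Y+\tfrac34\dx(Y^2)=E,\qquad\|E\|_{C_TH^{-\s}}\les N^{-\s}\gamma\Theta .
\end{equation}
The implicit constants depend only on $K$ and $\s$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{THM:2}]
Apply Proposition~\ref{PROP:high} with $\eps=K\dl^{3/2}$. It shows that $Z$ exists on $[0,T]$ for every $T\le c\log\frac1\dl$, with $\gamma\le2K$. In particular, $\Theta\les1$.

\smallskip\noindent
\textbf{Step 1: the estimate in $H^{-\s}$.}
By \eqref{disp} and $\dl^2=N^{-5}$, we have
\begin{equation}\label{mu}
\mu(\xi):=\om_\dl(\xi)-\dl^{-2}\xi+\tfrac16\xi^3=\tfrac{19}{360}N^{-5}\xi^5\big(1+O(\dl^2N^2)\big),\qquad|\xi|\le4N .
\end{equation}
In particular, $\jb\xi^{-\s}|\mu(\xi)|\les N^{-\s}\vt(\xi)$ in this range. By Proposition~\ref{PROP:low}, the function $Y$ solves \eqref{fKDV} with
\begin{equation}\label{F}
F=E-i\mu(D)Y,\qquad\|F\|_{C_TH^{-\s}}\les N^{-\s}\Theta .
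\end{equation}
On the support of $1-\chi$ we have $|\xi|\ge N$ and $\vt=1$. Together with \eqref{low1}, this gives $\|Y-Z_+\|_{C_TH^{-\s}}\les N^{-\s}\Theta$. We apply Lemma~\ref{LEM:KdV}\,(ii) to $Y$ and $w_+$, and use the reflection symmetry for the other component. This yields
\begin{equation}\label{weak}
\|Z-w\|_{C_TH^{-\s}}\le Ce^{CT}N^{-\s}\Theta ,
\end{equation}
and \eqref{main1} follows.

\smallskip\noindent
\textbf{Step 2: the estimate in $L^2$.}
Set $\mathcal E=\|Z-w\|_{C_TL^2}$ and $\kappa=\|\vt(D)^\s w\|_{C_TL^2}$. Since $\vt\le\vt^\s\le1$, we have
\begin{equation}\label{Th}
\Theta\le N^{-1}+\mathcal E+\kappa .
\end{equation}
The conservation of $H$, together with \eqref{QR} and \eqref{scale}, gives $\|Z(t)\|^2=\|Z_0\|^2+O(\dl^{3/2})$. Also $\|w(t)\|=\|Z_0\|$. Therefore
\[
\|Z-w\|^2=\|Z\|^2-\|w\|^2-2(Z-w,w)\le C\dl^{\frac32}+2\kappa\,\|\vt(D)^{-\s}(Z-w)\| .
\]
Note that $\vt^{-\s}\le1+N^\s\jb\xi^{-\s}$ and $\dl^{3/2}\le N^{-2}$. From \eqref{weak} and \eqref{Th} we obtain
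\[
\mathcal E^2\le CN^{-2}+Ce^{CT}\kappa\,(N^{-1}+\mathcal E+\kappa),
\]
and hence $\mathcal E\le Ce^{CT}(\kappa+N^{-1})$.

It remains to bound $\kappa$. Let $\widetilde w$ solve \eqref{KDVd} with data $\ind_{\jb D\le N}Z_0$. By Lemma~\ref{LEM:KdV}\,(i),
\[
\kappa\le\|w-\widetilde w\|_{C_TL^2}+N^{-\s}\|\widetilde w\|_{C_TH^\s}\le Ce^{CT}\|\vt(D)^\s Z_0\| .
\]
This proves \eqref{main2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:1}]
Take $\s=\frac14$. By dominated convergence,
\[
\|\vt(D)^\s Z_0^\dl\|\le\|Z_0^\dl-u_0\|+\|\vt(D)^\s u_0\|\longrightarrow0 .
\]
Let $w^\dl$ solve \eqref{KDVd} with data $Z_0^\dl$. By Theorem~\ref{THM:2}, $Z^\dl$ exists on $[0,T]$ for small $\dl$, and $Z^\dl-w^\dl\to0$ in $C_TL^2$. The functions $u_\pm(t,x\mp\dl^{-2}t)$ solve \eqref{KDVd} with data $u_{0,\pm}$. By Lemma~\ref{LEM:KdV}\,(i), their distance from $w^\dl_\pm$ in $C_TL^2$ also tends to zero.
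\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:3}]
Let $\gamma_0=\|Z_0\|$, $T=1$, and $\s=\frac14$. For small $\dl$, Proposition~\ref{PROP:high} applies with $\eps=2\dl^{3/2}\gamma_0$. It gives $\gamma\le4\gamma_0$, and so $\Theta\le5\gamma_0$. Let $Y$ be given by Proposition~\ref{PROP:low} with $K=1$, and set $d=Y-w_+$. Since $\chi=1$ on $[-N,N]$, the bounds \eqref{low1} and \eqref{low2} give
\[
\|d(0)\|+\|\PP_{\le N}(Y-Z_+)\|_{C_1L^2}+\|\PP_{\le N}E\|_{C_1L^2}\les\gamma_0^2 .
\]
By \eqref{low1} and \eqref{F}, Lemma~\ref{LEM:KdV}\,(iii) applies with $M\les\gamma_0$ and $\rho\les N^{-\s}\gamma_0$. Since $\|\PP_{\le N}f\|\les N^\s\|f\|_{H^{-\s}}$, we obtain
\[
\PP_{\le N}d(1)=-i\mu(D)\PP_{\le N}\int_0^1S(1-t)Y(t)\,dt+O_{L^2}(\gamma_0^2).
\]
The same lemma gives $Y(t)=S(t)Z_{0,+}+d(t)+O_{L^2}(\gamma_0^2)$. By \eqref{mu}, $|\mu|\les1$ on $[-N,N]$ and $|\mu|\sim1$ on the support of $\widehat Z_{0,+}$. Hence
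\[
\gamma_0\sim\|\mu(D)Z_{0,+}\|\les\|\PP_{\le N}d\|_{C_1L^2}+\gamma_0^2\les\|\PP_{\le N}(Z_+-w_+)\|_{C_1L^2}+\gamma_0^2 .
\]
The last term is absorbed when $\gamma_*$ is small.
\end{proof}

\section{High frequency analysis: beyond the cubic lifespan}

In this section, we prove Proposition~\ref{PROP:high}. We work with the unscaled solution.

\subsection{The cubic lifespan theorem}

The result of \cite{HIT} is stated in holomorphic coordinates. Let $\alpha\mapsto\alpha+W(t,\alpha)$ be the parametrization of the free surface given by the conformal map from $\R\times(-1,0)$ onto the fluid domain. Let $Q$ be the trace of the complex velocity potential, and let $V=Q_\alpha/(1+W_\alpha)$. For integers $k\ge1$, set
\[
\nn_k=\|\im W\|_{H^{k+1}}+\|\im Q\|_{H^{\frac12}}+\|\im V\|_{H^{k+\frac12}} .
\]
This is equivalent to the norm $\|(W,Q)\|_{\mathcal H}+\|(W_\alpha,V)\|_{\mathcal H^k}$ of \cite{HIT}, where $V$ is denoted by $R$. For unit gravity and depth, their cubic lifespan theorem, including the propagation of higher regularity, reads as follows.

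\begin{oldtheorem}[\cite{HIT}]\label{THM:B}
There is $c_0>0$ such that, if $\nn_1(0)\le\eps$ and $\eps$ is small, then the solution exists for $|t|\le c_0\eps^{-2}$. On this interval, $\nn_k(t)\le C_k(\nn_k(0)+\eps)$ for every $k\ge1$ for which the right-hand side is finite.
\end{oldtheorem}

We need only a crude comparison with the Eulerian norms. With $X=\alpha+\re W$, the variables are related by
\[
\im W=\eta\circ X=\cc(D)^2\re W_\alpha,\qquad
\re Q_\alpha=X_\alpha\,(v\circ X),\qquad
\im Q=\cc(D)^2\re Q_\alpha .
\]
For $j\ge1$ and a surface that is small in $H^{j+1}$, the usual product and composition estimates give
\[
\|W_\alpha\|_{H^j}\sim\|\im W\|_{H^{j+1}}\sim\|\eta\|_{H^{j+1}},\qquad
\|Q_\alpha\|_{H^j}\sim\|\im Q\|_{H^{j+1}}\sim\|v\|_{H^j},
\]
as well as $\|V-Q_\alpha\|_{H^j}\les\|W_\alpha\|_{H^j}\|Q_\alpha\|_{H^j}$. Taking $j=k$ and $j=k+1$, we find that
\begin{equation}\label{comp}
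\|U\|_{H^k}\les\nn_k\qquad\text{and}\qquad\nn_k\les\|U\|_{H^{k+2}},
\end{equation}
each inequality being valid when its right-hand side is small.

\subsection{An almost conserved norm}

Direct iteration of Theorem~\ref{THM:B} does not suffice, because the norm may grow by a fixed factor at each step and the time steps then shrink geometrically. The next lemma prevents this growth for a lower norm. It is allowed to lose derivatives.

\begin{lemma}\label{LEM:ac}
Let $U$ solve \eqref{WW} on $[0,t_1]$, with $\|U\|_{C_{t_1}H^{17}}\le\eps_1$ and $\eps_1$ small. Then
\[
\|z(t)\|_{H^5}^2\le\|z(0)\|_{H^5}^2+C\eps_1^3+C\eps_1^{\frac{25}6}t,\qquad0\le t\le t_1 .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: a modified energy.}
Write $H_3(z)=\mathcal C(z,z,z)$, where $\mathcal C$ is the symmetric trilinear form
\[
\mathcal C(f^1,f^2,f^3)=\sum_{\iota\in\{\pm\}^3}\int_{\xi_1+\xi_2+\xi_3=0}h_\iota(\xi_1,\xi_2,\xi_3)\prod_{j=1}^3\widehat{f^j_{\iota_j}}(\xi_j)\,d\xi_1d\xi_2 .
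\]
By \eqref{Q}, $|h_\iota|\les\jb\ell$, where $\ell=\max_j|\xi_j|$. Let $g(\xi)=\jb\xi^{10}\om(\xi)$, and set
\[
r_\iota=\frac{\sum_j\iota_jg(\xi_j)}{\sum_j\iota_j\om(\xi_j)} .
\]
We claim that $|r_\iota|\les\jb\ell^{10}$. Since $g$ is odd, $|g''(\xi)|\les|\xi|\jb\xi^{15/2}$. For $\xi_1,\xi_2\ge0$, it follows that
\[
|g(\xi_1)+g(\xi_2)+g(\xi_3)|=\Big|\int_0^{\xi_1}\!\!\int_0^{\xi_2}g''(s+s')\,ds\,ds'\Big|\les|\xi_1\xi_2\xi_3|\jb\ell^{\frac{15}2},
\]
and the resulting bound holds for all frequencies by symmetry. By the mean value theorem,
\[
|g(\xi_1)+g(\xi_2)-g(\xi_3)|\les|\xi_3|\jb\ell^{\frac{19}2}.
\]
The claim now follows from \eqref{res1} when the three signs agree, and from \eqref{res2} otherwise.

Let $\widetilde{\mathcal C}$ be the symmetric trilinear form with symbols $r_\iota h_\iota$. These are $O(\jb\ell^{11})$, and the two largest frequencies are comparable. Hence
\[
|\widetilde{\mathcal C}(f^1,f^2,f^3)|\les\prod_{j=1}^3\|f^j\|_{H^6}.
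\]
Set $\mathcal N=-\dx(\QQ+\RR)$. From \eqref{sys} and \eqref{Ham}, we have
\begin{align*}
\tfrac d{dt}\|z\|_{H^5}^2&=3\,\mathcal C(\A\jb D^{10}z,z,z)-2(\jb D^{10}z,\dx\RR),\\
\tfrac d{dt}\widetilde{\mathcal C}(z,z,z)&=-3\,\widetilde{\mathcal C}(\A z,z,z)+3\,\widetilde{\mathcal C}(\mathcal N,z,z).
\end{align*}
After symmetrization, the first terms on the right have symbols $\pm ih_\iota\sum_j\iota_jg(\xi_j)$, and so they cancel. By \eqref{QR} with $j=7$,
\begin{equation}\label{ME}
\Big|\tfrac d{dt}\big(\|z\|_{H^5}^2+\widetilde{\mathcal C}(z,z,z)\big)\Big|\les\eps_1^3\beta_7(t),\qquad|\widetilde{\mathcal C}(z,z,z)|\les\eps_1^3 .
\end{equation}

\noindent
\textbf{Step 2: dispersion on short intervals.}
By \eqref{QR} with $j=12$, we have $\|\mathcal N\|_{H^{11}}\les\eps_1^2$. The functions $\eta$, $v$, and $\TT v$ are obtained from $z_\pm$ by Fourier multipliers of order at most $\frac12$. Let $J\subset[0,t_1]$ be an interval of length at most $\eps_1^{-1}$. Duhamel's formula and Lemma~\ref{LEM:om}\,(ii) give
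\[
\int_J\beta_7\,dt\les\eps_1^{-\frac56}\big(\|z\|_{L^\infty(J;H^{11})}+\|\mathcal N\|_{L^1(J;H^{11})}\big)\les\eps_1^{\frac16}.
\]
Summing over such intervals, we get $\int_0^t\beta_7\les(1+\eps_1t)\eps_1^{1/6}$. The lemma follows by integrating \eqref{ME}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP:high}]
By \eqref{comp}, there is a constant $C_*$ such that $\|z\|_{H^5}\le2\eps$ implies $\nn_1\le C_*\eps$. Set $\tau=c_0(C_*\eps)^{-2}$. Using \eqref{comp} again, fix an absolute constant $A\ge2$ so large that $\nn_{17}(0)\le A\eps$, that $\|U\|_{H^{17}}\le A\nn_{17}$ whenever $\nn_{17}$ is small, and that $A\ge C_{17}(1+C_*)$.

We claim that, for every integer $n\ge0$ with $A^{n+2}\le\eps^{-1/50}$, the solution exists on $[0,n\tau]$ and satisfies
\[
\|z(t)\|_{H^5}\le2\eps,\qquad\nn_{17}(t)\le A^{n+1}\eps,\qquad0\le t\le n\tau .
\]
This holds for $n=0$. Assume it for $n-1$. Theorem~\ref{THM:B}, applied at time $(n-1)\tau$, extends the solution to $[0,n\tau]$, with
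\[
\nn_{17}\le C_{17}(A^n+C_*)\eps\le A^{n+1}\eps .
\]
Therefore $\|U\|_{H^{17}}\le A^{n+2}\eps\le\eps^{49/50}$ on $[0,n\tau]$. We apply Lemma~\ref{LEM:ac} on this whole interval, with $\eps_1=\eps^{49/50}$. Since $n\tau\les\eps^{-2}\log\frac1\eps$, we obtain
\[
\|z(t)\|_{H^5}^2\le\eps^2+C\eps^{\frac{147}{50}}+C\eps^{2+\frac1{12}}\log\tfrac1\eps\le4\eps^2
\]
for small $\eps$. This closes the induction. The largest admissible $n$ is comparable to $\log\frac1\eps$, which gives the stated lifespan.
\end{proof}

\section{Low frequency analysis: normal form method}\label{SEC:NF}

In this section, we prove Proposition~\ref{PROP:low}. All estimates are at a fixed time $t\in[0,T]$. We use repeatedly that
\[
\dl=N^{-\frac52},\qquad\gamma\les1,\qquad N^{-1}\le\Theta\les1 .
\]
In bilinear symbols, we write $\xi=\xi_1+\xi_2$ and $\lambda=\max(|\xi_1|,|\xi_2|)$. The pair of signs $\iota=(\iota_1,\iota_2)$ ranges over $(+,+)$, $(+,-)$, and $(-,-)$.

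\subsection{The scaled system}

By \eqref{scale} and \eqref{sys},
\begin{equation}\label{Zeq}
\dt Z_\pm\pm i\om_\dl(D)Z_\pm+\dx G_\pm=0,\qquad
G_\pm=\sum_\iota\Op[q^\pm_\iota](Z_{\iota_1},Z_{\iota_2})+\RR^\dl_\pm .
\end{equation}
The symbols $q^\pm_\iota$ are those of \eqref{Q}, evaluated at $(\dl\xi_1,\dl\xi_2)$. For example,
\[
q^+_{++}=\frac{1-\tanh(\dl\xi)\tanh(\dl\xi_2)}{2\,\cc(\dl\xi_2)}
+\frac{\cc(\dl\xi)\big(1+\tanh(\dl\xi_1)\tanh(\dl\xi_2)\big)}{4\,\cc(\dl\xi_1)\,\cc(\dl\xi_2)} .
\]
All these symbols are real and even, and
\begin{equation}\label{q}
|q^\pm_\iota|\les\jb{\dl\xi_1}^{\frac12}\jb{\dl\xi_2}^{\frac12},\qquad
q^+_{++}=\tfrac34+O(\dl^2\lambda^2)\quad\text{for }\dl\lambda\le1 .
\end{equation}
The remainder is $\RR^\dl(t,x)=\dl^{-4}\RR(\dl^{-3}t,\dl^{-1}x)$. By \eqref{QR} with $j=1$,
\begin{equation}\label{Rd}
\|\RR^\dl\|\les\dl^{-\frac72}\big(\dl^{\frac32}\gamma\big)^3=\dl\gamma^3 .
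\end{equation}

\begin{lemma}\label{LEM:G}
For $L\ge N$, we have $\|\PP_{\le L}\dx G_\pm\|\les L^{3/2}\jb{\dl L}^{1/2}\gamma\Theta$.
\end{lemma}

\begin{proof}
Let $|\xi|\le L$, and suppose for instance that $|\xi_1|\ge|\xi_2|$. Then $|\xi|\les L\vt(\xi_1)$. By \eqref{q}, we also have $|q^\pm_\iota|\les\jb{\dl L}^{1/2}\jb{\dl\xi_2}$. By the Cauchy--Schwarz inequality, the Fourier transform of the quadratic part of $\dx G_\pm$ is therefore $O(L\jb{\dl L}^{1/2}\gamma\Theta)$ on $[-L,L]$. Integration in $\xi$ gives the claimed bound for this part. By \eqref{Rd}, the remainder contributes $O(L\dl\gamma^3)$, which is smaller.
\end{proof}

\subsection{The normal form reduction}

Applying $\chi(D)$ to \eqref{Zeq}, we get
\begin{equation}\label{chiZ}
(\dt+i\om_\dl(D))\chi(D)Z_++\tfrac34\dx\big((\chi(D)Z_+)^2\big)
=-\dx\sum_\iota\Op[n_\iota](Z_{\iota_1},Z_{\iota_2})-\dx\chi(D)\RR^\dl_+ ,
\end{equation}
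where
\[
n_{++}=\chi(\xi)q^+_{++}-\tfrac34\chi(\xi_1)\chi(\xi_2),\qquad
n_{+-}=\chi(\xi)q^+_{+-},\qquad n_{--}=\chi(\xi)q^+_{--}.
\]
Two pieces of these symbols are small enough to be estimated directly. They are
\[
n^0_{++}=\chi(\xi)\big(q^+_{++}-\tfrac34\big)\ind_{\lambda\le8N},\qquad
n^0_{+-}=n_{+-}\ind_{|\xi_2|\le\dl^2},
\]
and we set $n^0_{--}=0$. We remove the rest by a quadratic change of unknown. Define
\[
\Phi_\iota=\om_\dl(\xi)-\iota_1\om_\dl(\xi_1)-\iota_2\om_\dl(\xi_2),\qquad
m_\iota=\frac{\xi\,(n_\iota-n^0_\iota)}{\Phi_\iota},
\]
and
\[
B=\sum_\iota\Op[m_\iota](Z_{\iota_1},Z_{\iota_2}),\qquad Y=\chi(D)Z_++B .
\]
The symbols $m_\iota$ are real, even, and supported in $|\xi|\le4N$. Thus $Y$ is real-valued and has the required frequency support.

We split $m_\iota=m_\iota^{\rm reg}+m_\iota^{\rm sing}$, where $m^{\rm sing}_{+-}=m_{+-}\ind_{\lambda\le8N}$ and $m^{\rm sing}_{++}=m^{\rm sing}_{--}=0$. The singular part describes the displacement of a right-moving wave by a much longer left-moving one.

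\begin{lemma}\label{LEM:m}
We have
\begin{align}
|m_\iota^{\rm reg}|&\les\vt(\lambda)(N+\lambda)^{-2}\jb{\dl\lambda}^{\frac72},\label{mreg}\\
|m_{+-}^{\rm sing}|&\les\dl^2\frac{|\xi|}{|\xi_2|}\ind_{|\xi_2|>\dl^2}\ind_{\lambda\le8N}.\label{msing}
\end{align}
\end{lemma}

\begin{proof}
Lemma~\ref{LEM:om}\,(i), applied to the frequencies $\dl\xi_1$, $\dl\xi_2$, and $-\dl\xi$, gives
\[
|\Phi_{++}|\ges\frac{|\xi\xi_1\xi_2|}{\jb{\dl\lambda}^{5/2}},\qquad
|\Phi_{+-}|\ges\frac{|\xi_2|}{\dl^2\jb{\dl\lambda}^{1/2}},\qquad
|\Phi_{--}|\ges\frac{|\xi|}{\dl^2\jb{\dl\lambda}^{1/2}} .
\]

\noindent
$\bullet$ \textbf{Case 1:} $\lambda>8N$.
Here $n_\iota-n_\iota^0=\chi(\xi)q^+_\iota=O(\jb{\dl\lambda})$. On the support of this symbol, $|\xi|\le2N$ and $|\xi_1|\sim|\xi_2|\sim\lambda$. Hence
\[
|m_{++}|\les\lambda^{-2}\jb{\dl\lambda}^{\frac72},\qquad
|m_{+-}|+|m_{--}|\les\dl^2\jb{\dl\lambda}^{\frac32}\le\lambda^{-2}\jb{\dl\lambda}^{\frac72}.
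\]

\noindent
$\bullet$ \textbf{Case 2:} $\lambda\le8N$.
Now $\jb{\dl\lambda}\sim1$, and \eqref{msing} is immediate. Also, $|m_{--}|\les\dl^2\le N^{-2}\vt(\lambda)$. Finally,
\[
n_{++}-n^0_{++}=\tfrac34\big(\chi(\xi_1+\xi_2)-\chi(\xi_1)\chi(\xi_2)\big).
\]
This function vanishes for $\lambda\le\frac N2$. It also vanishes on both coordinate axes, and so it is $O(N^{-1}\min(|\xi_1|,|\xi_2|))$. Consequently, $|m_{++}|\les(N\lambda)^{-1}\ind_{\lambda>N/2}\les N^{-2}\vt(\lambda)$.
\end{proof}

By Lemma~\ref{LEM:exp}, $Z\in C^1([0,T];H^{13})$. Lemma~\ref{LEM:m} then shows that $Y\in C^1([0,T];L^2)$. Using \eqref{Zeq}, we compute
\[
(\dt+i\om_\dl(D))B=\dx\sum_\iota\Op[n_\iota-n^0_\iota](Z_{\iota_1},Z_{\iota_2})+E_1,
\]
where
\[
E_1=-\sum_\iota\Big(\Op[m_\iota](\dx G_{\iota_1},Z_{\iota_2})+\Op[m_\iota](Z_{\iota_1},\dx G_{\iota_2})\Big).
\]
Adding this to \eqref{chiZ}, we obtain the equation in \eqref{low2}, with $E=E_0+E_1+E_2$ and
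\begin{align*}
E_0&=-\dx\sum_\iota\Op[n^0_\iota](Z_{\iota_1},Z_{\iota_2})-\dx\chi(D)\RR^\dl_+,\\
E_2&=\tfrac34\dx\big(B\,(2\chi(D)Z_++B)\big).
\end{align*}

\subsection{Proof of Proposition~\ref{PROP:low}}

We use three elementary inequalities. If $\widehat f$ is supported in $|\xi|\le8N$, then
\begin{equation}\label{elem}
\|f\|_{H^{-\s}}\les N^{\frac12-\s}\|\widehat f\|_{L^\infty},\qquad
\|\dx f\|_{H^{-\s}}\les N^{1-\s}\|f\| .
\end{equation}
The first of these is where we need $\s<\frac12$. Moreover, for every $f\in L^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\int_{|\xi_2|\le\dl^2}|\widehat f(\xi_2)|\,d\xi_2+\dl^2\int_{|\xi_2|>\dl^2}\frac{|\widehat f(\xi_2)|}{|\xi_2|}\,d\xi_2\les\dl\|f\| .
\end{equation}
Note also that $\jb{\dl\xi_1}\sim\jb{\dl\xi_2}\sim\jb{\dl\lambda}$ whenever $|\xi|\le4N$.

\smallskip\noindent
\textbf{Step 1: the correction $B$.}
In \eqref{mreg}, we assign the weight $\vt(\lambda)$ to the input of higher frequency and the weight $\jb{\dl\lambda}^{7/2}$ to the other input. By the Cauchy--Schwarz inequality, the regular part of $B$ has Fourier transform of size $O(N^{-2}\gamma\Theta)$. Hence its $L^2$-norm is $O(N^{-3/2}\gamma\Theta)$.

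For the singular part, \eqref{msing} gives
\[
|m^{\rm sing}_{+-}|\les\dl^2\ind_{\lambda\le8N}+N\vt(\xi_1)\frac{\dl^2}{|\xi_2|}\ind_{|\xi_2|>\dl^2}.
\]
The first term satisfies \eqref{mreg}. By Young's inequality and \eqref{CS}, the second term contributes $O(N\Theta\,\dl\gamma)=O(N^{-3/2}\gamma\Theta)$. This proves \eqref{low1}.

\smallskip\noindent
\textbf{Step 2: the error $E_0$.}
By \eqref{q}, $|n^0_{++}|\les\dl^2N^2=N^{-3}$. The symbol $n^0_{+-}$ is bounded, since $\lambda\le3N$ on its support. From \eqref{elem}, \eqref{CS}, and \eqref{Rd}, we obtain
\[
\|E_0\|_{H^{-\s}}\les N^{1-\s}\big(N^{-3}N^{\frac12}\gamma^2+\dl\gamma^2+\dl\gamma^3\big)\les N^{-\frac32-\s}\gamma\le N^{-\s}\gamma\Theta .
\]

\smallskip\noindent
\textbf{Step 3: the error $E_1$.}
Write $E_1=E_1^{\rm reg}+E_1^{\rm sing}$ according to the splitting of the symbols. For the regular part, we decompose into the regions $\lambda\le8N$ and $\frac L2<\lambda\le L$, where $L=2^jN$ and $j\ge4$. In the region $\lambda\sim L$, both inputs have frequency comparable to $L$, so the factor $Z$ has $L^2$-norm $O(\jb{\dl L}^{-5}\gamma)$. By \eqref{mreg}, Lemma~\ref{LEM:G}, and the Cauchy--Schwarz inequality,
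\[
\big\|\widehat{E_1^{\rm reg}}\big\|_{L^\infty}
\les\sum_{L=2^jN,\ j\ge3}L^{-2}\jb{\dl L}^{\frac72}\cdot L^{\frac32}\jb{\dl L}^{\frac12}\gamma\Theta\cdot\jb{\dl L}^{-5}\gamma
\les N^{-\frac12}\gamma^2\Theta .
\]
By \eqref{elem}, it follows that $\|E_1^{\rm reg}\|_{H^{-\s}}\les N^{-\s}\gamma^2\Theta$.

For the singular part, \eqref{msing}, \eqref{CS}, and Young's inequality give
\[
\|\Op[m^{\rm sing}_{+-}](f,g)\|_{H^{-\s}}\les N^{1-\s}\dl\,\|\PP_{\le8N}f\|\,\|\PP_{\le8N}g\| .
\]
Hence, by Lemma~\ref{LEM:G},
\[
\|E_1^{\rm sing}\|_{H^{-\s}}\les N^{1-\s}\dl\cdot N^{\frac32}\gamma\Theta\cdot\gamma=N^{-\s}\gamma^2\Theta .
\]

\smallskip\noindent
\textbf{Step 4: the error $E_2$.}
The Fourier transform of $E_2$ is supported in $|\xi|\le8N$. By \eqref{low1}, it is bounded by
\[
CN\|B\|\big(\gamma+\|B\|\big)\les N^{-\frac12}\gamma^2\Theta .
\]
Thus \eqref{elem} gives $\|E_2\|_{H^{-\s}}\les N^{-\s}\gamma^2\Theta$.

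\smallskip
Steps 2--4 prove \eqref{low2}. This completes the proof of Proposition~\ref{PROP:low}, and with it the proofs of Theorems~\ref{THM:1}--\ref{THM:3}.\qed

\end{document}
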